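\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\db}{\bar{\partial}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}

\title[Milnor--Thom and B\'ezout inequalities]{Milnor--Thom and B\'ezout inequalities for pseudoholomorphic submanifolds, with applications to fixed point sets}
\author{Claude}
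\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that volume bounds topology for the pseudoholomorphic submanifolds of a closed symplectic manifold with a tame almost complex structure. A submanifold of complex dimension $p$ and volume $V$ carries a Morse function with at most $CV^{p+1}$ critical points, and the exponent is optimal. This extends to all dimensions the recent quadratic genus bound for embedded curves \cite{Zh26a}. We then bound the number of components and the Betti numbers of an arbitrary intersection of such submanifolds, with no transversality assumption. It follows that the Betti numbers of the fixed point set of a pseudoholomorphic map are bounded linearly by the norm of its action on cohomology.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Let $(M,\omega)$ be a closed symplectic manifold and let $J$ be a smooth almost complex structure tamed by $\omega$, i.e.\ $\omega(v,Jv)>0$ for $v\neq0$. By a pseudoholomorphic submanifold we mean a nonempty closed embedded submanifold $Y\subset M$, of constant real dimension $2p\geq2$, with $J(TY)=TY$. Its degree
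$$
\deg Y=\int_Y\omega^p
$$
depends only on its homology class and is comparable to its Riemannian volume. For a compact set $W$ we write $b(W)$ for the total dimension of its \v{C}ech cohomology over a field. No estimate below depends on the choice of the field.

When $M$ is a projective space with its standard structure, the degree controls the topology. The theorems of J. Milnor \cite{Mi64} and R. Thom \cite{Th65} bound the Betti numbers of any subvariety by a polynomial in its degree. B\'ezout's inequality bounds the number of components of any intersection by the product of the degrees \cite{Fu84}. These results rest on polynomial equations and linear projections, and a non-integrable $J$ provides neither.

For curves the non-integrable problem has a long history. In dimension four the genus is bounded by the adjunction inequality of M. Gromov and D. McDuff \cite{Gr85,Mc91}. In higher dimensions a bound has to depend on $J$, because a single homology class contains symplectic surfaces of arbitrarily large genus \cite{Li05}. A. Doan and T. Walpuski \cite{DW21} studied the question of whether a bound exists for a given $J$, and obtained one in dimension six under a rigidity hypothesis. Very recently Z. Zhang \cite{Zh26a,Zh26b} has shown that, for every $J$, the genus of a simple curve is at most quadratic in its area. His proof computes the self-intersection of the diagonal in the square of the curve.

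We answer the same question for submanifolds of every dimension. As far as we know, for $p\geq2$ and non-integrable $J$ it was open whether the Betti numbers of the pseudoholomorphic submanifolds in a given homology class are bounded at all. The following notion takes the place of holomorphic maps to projective varieties.

\begin{definition}\label{def:qh}
Let $Z$ be an almost complex manifold with a Riemannian metric and let $K$ be a K\"ahler manifold. A smooth map $f:Z\to K$ is $B$-quasiholomorphic if $|\db f(v)|\leq B|v|$ for all $v\in TZ$.
\end{definition}

No bound is imposed on $\partial f$. We shall see that the Gauss map of $Y$, with values in a Grassmannian, and the secant map of $Y$, with values in a projective space, are $B$-quasiholomorphic with $B$ independent of $Y$. This leads to our first result.

\begin{theorem}\label{thm:MT}
There is a constant $C=C(M,\omega,J)$ such that every pseudoholomorphic submanifold $Y$ of complex dimension $p$ has a Morse function with at most $C(\deg Y)^{p+1}$ critical points. In particular
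$$
b(Y)\leq C(\deg Y)^{p+1}.
$$
One constant serves for any $C^1$-bounded set of uniformly tamed structures $J$.
\end{theorem}

The hypersurfaces of $\CP^{p+1}$ show that the exponent cannot be lowered. For $p=1$ our argument reduces in essence to that of \cite{Zh26a,Zh26b}, where an almost holomorphic estimate for secants already appears. In higher dimensions one has to control every power of the canonical class. We do this by induction, imitating the double point divisor of a generic projection \cite{BM93}. The tool is a positivity theorem for mixed products of forms pulled back by quasiholomorphic maps.

Next we turn to intersections. These may be singular and of excess dimension, and their local structure is delicate (see \cite{WZ18}). Our estimates need no information about that structure.

\begin{theorem}\label{thm:bezout}
For every $r\geq2$ there is a constant $C=C(M,\omega,J,r)$ such that the intersection of any pseudoholomorphic submanifolds $Y_1,\ldots,Y_r$ has at most $C\deg Y_1\cdots\deg Y_r$ connected components.
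\end{theorem}

\begin{theorem}\label{thm:sing}
For every $r\geq2$ there is a constant $C=C(M,\omega,J,r)$ such that any pseudoholomorphic submanifolds $Y_1,\ldots,Y_r$, of complex dimensions $p_1,\ldots,p_r$, satisfy
$$
b(Y_1\cap\cdots\cap Y_r)\leq C\prod_{i=1}^r(\deg Y_i)^{p_i+1}.
$$
\end{theorem}

A more precise form of Theorem \ref{thm:sing} has a dynamical consequence. V. Arnold \cite{Ar90} asked how fast the topology of the intersection of two submanifolds can grow when one of them is moved by the iterates of a map. He proved an exponential bound for generic data. For general smooth data there is no such bound, even for the number of isolated periodic points \cite{Ka00}. On K\"ahler manifolds the number of isolated periodic points of a dominant meromorphic map grows at most exponentially, by a theorem of T.-C. Dinh, V.-A. Nguy\^en and T. T. Truong \cite{DNT17}. For pseudoholomorphic maps we bound all the Betti numbers, without genericity or integrability.

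\begin{corollary}\label{cor:dyn}
Fix a norm on $H^*(M;\R)$ and pseudoholomorphic submanifolds $Y,Y'$. There is a constant $C$ such that every pseudoholomorphic map $f:M\to M$ satisfies
$$
b(\Fix f)\leq C\|f^*\|,\qquad b(Y\cap f^{-1}(Y'))\leq C\|f^*\|.
$$
In particular both numbers grow at most exponentially under iteration of $f$.
\end{corollary}

Two limitations should be mentioned. We use that $\omega$ is closed, whereas the genus bound of \cite{Zh26a} holds on any compact almost Hermitian manifold. Also, we bound the number of handles of $Y$, but we do not prove that the submanifolds of a given degree have finitely many diffeomorphism types.

Section \ref{sec:gauss} develops the properties of quasiholomorphic maps and proves Theorem \ref{thm:MT}. Theorem \ref{thm:bezout} is proved in Section \ref{sec:bezout} and Theorem \ref{thm:sing} in Section \ref{sec:sing}. In Section \ref{sec:appl} we deduce Corollary \ref{cor:dyn}, estimate all the Chern numbers and give examples.

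\section{The Gauss map of a pseudoholomorphic submanifold}\label{sec:gauss}

Our aim here is to bound the volume of the graph of the Gauss map. Theorem \ref{thm:MT} then follows by averaging over height functions.

\subsection{Quasiholomorphic maps and critical points}

Fix an embedding $M\subset\R^m$ and measure tangent vectors with the euclidean norm. We regard $J_x$ as an $m\times m$ matrix which vanishes on the normal space at $x$. Choose $\Lambda\geq1$ such that
$$
|v|^2\leq\Lambda\,\omega(v,Jv),\qquad |J_x|\leq\Lambda,\qquad |J_x-J_y|\leq\Lambda|x-y|.
$$
In this Section a constant is \emph{universal} if it depends only on $(M,\omega)$, the embedding and $\Lambda$, and $C$ denotes such a constant. The powers $M^r$ carry the product structures. The Fubini--Study form $\omega_{FS}$ has integral $1$ on a line.

Let $Z\subset M$ be a $J$-invariant submanifold, not necessarily closed, and let $A>0$. To a map $f$ from $Z$ to a K\"ahler manifold $(K,\omega_K)$ we attach a closed $2$-form and a hermitian metric on $Z$:
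$$
\Omega_f=A\omega+f^*\omega_K,\qquad h_f(v,v)=A\omega(v,Jv)+|\partial f(v)|^2.
$$
Let $P_f=h_f(J\cdot,\cdot)$ be the positive $(1,1)$-form of $h_f$. Forms of top degree are compared using the complex orientation. The next statement is our main tool; its proof is postponed to Subsection \ref{sub:pos}.

\begin{proposition}\label{prop:pos}
Given $B$, there is $A_0$, depending only on $B$ and on universal constants, with the following property. If $A\geq A_0$, if $Z$ has complex dimension $q$ and if $f_1,\ldots,f_q$ are $B$-quasiholomorphic maps on $Z$, then
$$
\Omega_{f_1}\wedge\cdots\wedge\Omega_{f_q}\geq\tfrac12\,P_{f_1}\wedge\cdots\wedge P_{f_q}>0.
$$
Moreover, the volume form of the graph of a $B$-quasiholomorphic map $f$ is at most $2\cdot5^q\,\Omega_f^q$.
\end{proposition}

To pass from volumes to critical points we use the averaging argument of S. Chern and R. Lashof \cite{CL57}, in the following form.

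\begin{lemma}\label{lem:count}
Let $\Sigma\subset\R^k$ be a closed submanifold and let $\Pi_z$ be the orthogonal projection onto its normal space at $z$. Let $F$ be a smooth function on $\Sigma$, with gradient $\nabla F:\Sigma\to\R^k$. Suppose that $H$ is a Riemannian metric on $\Sigma$ and that on an open set $U\subset\Sigma$
$$
|d\Pi(v)|\leq L|v|_H,\qquad |d(\nabla F)(v)|\leq L|v|_H.
$$
Then there is $u\in\R^k$, $|u|\leq1$, such that $F+\langle u,\cdot\rangle$ is a Morse function with at most $C(k,L)\vol_H(\Sigma)$ critical points in $U$.
\end{lemma}

{\bf Proof.}
Define $\Phi(z,\nu)=\nu-\nabla F(z)$ on the normal bundle of $\Sigma$. The critical points of $F+\langle u,\cdot\rangle$ correspond to the points of $\Phi^{-1}(u)$, and they are nondegenerate when $u$ is a regular value. Since $\nu\perp\nabla F$, the inequality $|\Phi|\leq1$ implies $|\nu|\leq1$.

Let $z\in U$ and $|\nu|\leq1$. Lift an $H$-orthonormal basis of $T_z\Sigma$ by means of the section $z'\mapsto\Pi_{z'}\nu$. The images of these lifts under $d\Phi$ have norm at most $2L$, and $\Phi$ is an isometry on each fibre. So the Jacobian of $\Phi$ with respect to $d\vol_H\,d\nu$ is at most $(2L)^{\dim\Sigma}$. By the area formula, the number of critical points in $U$, averaged over $|u|\leq1$, is at most $C(k,L)\vol_H(\Sigma)$. Sard's theorem provides a regular value for which this number does not exceed the average.
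\hfill$\Box$

\subsection{The powers of the canonical class}

For $v\in T_xM$ put $\kappa(v)=v-iJ_xv\in\C^m$. The map $\kappa$ is complex linear and $\re\kappa(v)=v$. The \emph{Gauss map} of a pseudoholomorphic submanifold $Y$ of complex dimension $p$ is
$$
\gamma:Y\to\Gr(p,m),\qquad\gamma(x)=\kappa(T_xY)=T^{1,0}_xY.
$$
We give the Grassmannian the K\"ahler form of its Pl\"ucker embedding and call $c$ the pull-back of this form by $\gamma$. If $\cS$ is the tautological subbundle then $\gamma^*\cS\cong TY$, so $[c]=-c_1(Y)$.

Define also
\begin{equation}\label{eq:s}
\sigma:M\times M\to\C^m,\qquad\sigma(x,y)=(1-iJ_x)(y-x).
\end{equation}
Since $\re\sigma=y-x$, this map vanishes exactly on the diagonal $\Delta$. The \emph{secant map} is $[\sigma]:(Y\times Y)\setminus\Delta\to\CP^{m-1}$, and we put $\theta=[\sigma]^*\omega_{FS}$. The two facts that we need about these maps are proved in Subsections \ref{sub:qh} and \ref{sub:res}.

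\begin{lemma}\label{lem:qh}
The maps $\gamma$ and $[\sigma]$ are $B$-quasiholomorphic for a universal $B$.
\end{lemma}

\begin{lemma}\label{lem:res}
Let $1\leq l\leq p+1$ and let $\Psi$ be a smooth closed form of degree $4p-2l$ on $Y\times Y$. Then $\theta^l\wedge\Psi$ is integrable, and
$$
\int_{(Y\times Y)\setminus\Delta}\theta^l\wedge\Psi=
\begin{cases}
0,& l<p,\\[1mm]
-\int_Y\Psi|_\Delta,& l=p,\\[1mm]
-\int_Yc\wedge\Psi|_\Delta,& l=p+1.
\end{cases}
$$
\end{lemma}

Fix a universal $A$ for which Proposition \ref{prop:pos} applies, with this $B$, both in $M$ and in $M\times M$. On $Y$ set
$$
\alpha=A\omega,\qquad\beta=\alpha+c=\Omega_\gamma,\qquad d_j=\int_Y\beta^j\wedge\alpha^{p-j}\quad(0\leq j\leq p).
$$
The form $\alpha$ is $\Omega_f$ for a constant map $f$. Hence all the $d_j$ are positive, and $d_0=A^p\deg Y$.

\begin{theorem}\label{thm:degrees}
Let $D=\binom{2p}{p}d_0$. Then $D\geq1$, and $d_j\leq D^jd_0$ for $0\leq j\leq p$.
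\end{theorem}

{\bf Proof.}
Subscripts denote pull-backs from the two factors of $Y\times Y$. For $0\leq j\leq p-1$ let
$$
\Psi=(\beta_1+\alpha_2)^j\wedge(\alpha_1+\alpha_2)^{p-1-j}.
$$
We apply Proposition \ref{prop:pos} on $(Y\times Y)\setminus\Delta$. As maps we take $p+1$ copies of $[\sigma]$, then $j$ copies of the Gauss map of the first factor, and $p-1-j$ constant maps. This gives
$$
\int(\alpha_1+\alpha_2+\theta)^{p+1}\wedge\Psi\geq0.
$$
Expanding in powers of $\theta$ and using Lemma \ref{lem:res}, we get
$$
\int_Y\big(c+2(p+1)\alpha\big)\wedge\Psi|_\Delta\leq\int_{Y\times Y}(\alpha_1+\alpha_2)^{2p-j}\wedge(\beta_1+\alpha_2)^j.
$$
The left hand side equals
$$
\int_Y\big(\beta+(2p+1)\alpha\big)\wedge(\alpha+\beta)^j\wedge(2\alpha)^{p-1-j},
$$
which is a combination of $d_0,\ldots,d_{j+1}$ with positive integer coefficients. The right hand side equals
$$
d_0\sum_{i=0}^j\binom{j}{i}\binom{2p-j}{p-i}d_i\leq D\max_{i\leq j}d_i.
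$$
Therefore $d_0+d_{j+1}\leq D\max_{i\leq j}d_i$. The case $j=0$ shows that $D\geq1$, and the result follows by induction on $j$.
\hfill$\Box$

In particular $\deg Y$ has a universal positive lower bound. Writing $c=\beta-\alpha$ we also obtain
\begin{equation}\label{eq:e}
e(Y):=\sum_{j=0}^p\Big|\int_Yc_1(Y)^j[\omega]^{p-j}\Big|\leq C(\deg Y)^{p+1}.
\end{equation}

{\bf Proof of Theorem \ref{thm:MT}.}
Let $H$ be the metric $|v|^2+|d\gamma(v)|^2$ on $Y$. By Proposition \ref{prop:pos} and Theorem \ref{thm:degrees},
$$
\vol_H(Y)\leq Cd_p\leq C(\deg Y)^{p+1}.
$$
Write $d_v$ for the ordinary derivative in the direction $v$. If $w$ is a vector field on $Y$, then $d\gamma(v)(\kappa w)$ is the class of $d_v(\kappa w)$ in $\C^m/\gamma$. Taking real parts, we see that the normal component of $d_vw$ has norm at most $C|d\gamma(v)||w|$. This bounds the second fundamental form of $Y$ in $\R^m$, so $|d\Pi(v)|\leq C|v|_H$. Now apply Lemma \ref{lem:count} with $F=0$ and $U=\Sigma=Y$. All the constants are universal, which gives the last assertion.
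\hfill$\Box$

\subsection{Positivity of mixed products}\label{sub:pos}

The metrics $h_{f_j}$ may be arbitrarily far from one another, so we need an estimate which is uniform in all of them. The normalization in its proof is the one used by L. Gurvits and A. Samorodnitsky \cite{GS02} for mixed discriminants.

\begin{lemma}\label{lem:mixed}
Let $h_1,\ldots,h_q$ be positive definite hermitian forms on $\C^q$, with associated $(1,1)$-forms $P_1,\ldots,P_q$. If the real $2$-forms $\phi_j$ satisfy $|\phi_j(v,w)|\leq|v|_{h_j}|w|_{h_j}$, then
$$
|\phi_1\wedge\cdots\wedge\phi_q|\leq C_q\,P_1\wedge\cdots\wedge P_q,
$$
where $C_q$ depends only on $q$.
\end{lemma}

{\bf Proof.}
The statement is unchanged if $(h_j,\phi_j)$ is replaced by $(t_jh_j,t_j\phi_j)$, with $t_j>0$ and $\prod t_j=1$. On this set of parameters $\det(\sum t_jh_j)$ tends to infinity at infinity, so it has a minimum. Rescale by a minimizer and choose a basis in which $\sum h_j$ is the identity matrix. The Lagrange equations say that the $h_j$ have equal traces, so $\tr h_j=1$. In this basis the coefficients of the $\phi_j$ are bounded, and hence so is the left hand side.

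The $q$-tuples of positive semidefinite matrices with $\sum h_j=1$ and $\tr h_j=1$ form a compact set. It is therefore enough to show that $P_1\wedge\cdots\wedge P_q>0$ for each such tuple. Write $h_j=\sum_k|\xi_{jk}|^2$ with complex linear forms $\xi_{jk}$. The product is a positive multiple of
$$
\sum_{k_1,\ldots,k_q}|\det(\xi_{1k_1},\ldots,\xi_{qk_q})|^2.
$$
For $I\subset\{1,\ldots,q\}$ the matrix $\sum_{j\in I}h_j$ has trace $|I|$ and eigenvalues at most $1$, so its rank is at least $|I|$. Thus the $\xi_{jk}$ with $j\in I$ span a space of dimension at least $|I|$. Rado's theorem \cite{Ra42} states that under this condition one can choose linearly independent vectors, one from each family. So one of the determinants is not zero.
\hfill$\Box$

{\bf Proof of Proposition \ref{prop:pos}.}
Write $h_j$, $P_j$, $\Omega_j$ for the objects attached to $f_j$, and let $\tau$ be the $(2,0)$-part of $A\omega$. We have $|v|^2\leq\Lambda A^{-1}|v|^2_{h_j}$. Hence $\tau+\bar\tau$ has $h_j$-norm at most a universal constant $C_1$, independent of $A$. Also $|\db f_j(v)|\leq\varepsilon|v|_{h_j}$ with $\varepsilon=B\sqrt{\Lambda/A}$. Assume that $\varepsilon\leq1$. Substituting $df_j=\partial f_j+\db f_j$ we find
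$$
\Omega_j=P_j+\tau+\bar\tau+E_j,\qquad|E_j(v,w)|\leq3\varepsilon|v|_{h_j}|w|_{h_j}.
$$

Consider first the product of the forms $P_j+\tau+\bar\tau$. For reasons of type, it is the sum of $P_1\wedge\cdots\wedge P_q$ and of terms
$$
\tau^l\wedge\bar\tau^l\wedge P_{j_1}\wedge\cdots\wedge P_{j_{q-2l}},\qquad l\geq1.
$$
These terms are nonnegative. Indeed, for any $(k,0)$-form $\chi$ the product of $i^{k^2}\chi\wedge\bar\chi$ with $q-k$ positive $(1,1)$-forms is nonnegative, and here $k=2l$.

By Lemma \ref{lem:mixed}, the terms of $\Omega_1\wedge\cdots\wedge\Omega_q$ containing some $E_j$ add up, in absolute value, to at most
$$
C_q\big((1+C_1+3\varepsilon)^q-(1+C_1)^q\big)\,P_1\wedge\cdots\wedge P_q.
$$
The coefficient is less than $1/2$ for $A$ large, which proves the first claim. For the second, if $A\geq\Lambda$ then $|v|^2+|df(v)|^2\leq5|v|^2_{h_f}$, and the volume form of $h_f$ is $P_f^q/q!$.
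\hfill$\Box$

\subsection{Derivatives of the secant and Gauss maps}\label{sub:qh}
\mbox{}

{\bf Proof of Lemma \ref{lem:qh}.}
For $(v,w)\in T_xM\times T_yM$, differentiating \eqref{eq:s} gives
\begin{equation}\label{eq:ds}
d\sigma(v,w)=\kappa(w)-\kappa(v)+i(J_y-J_x)w-i(d_vJ)(y-x).
\end{equation}
The first two terms are complex linear. Hence
\begin{equation}\label{eq:dbs}
|\db\sigma|\leq C|y-x|\leq C|\sigma|.
\end{equation}
The projection $\C^m\setminus\{0\}\to\CP^{m-1}$ is holomorphic, and its differential at $\sigma$ has norm at most $1/|\sigma|$. This proves the claim for $[\sigma]$.

For $v,w\in T_xY$ put $Q(v,w)=d\gamma(v)(\kappa w)\in\C^m/\gamma(x)$. This expression is complex linear in $w$. If we extend $v$ and $w$ to vector fields on $Y$, then $Q(v,w)$ is the class of $(1-iJ)d_vw-i(d_vJ)w$. Since $d_vw-d_wv$ is tangent to $Y$, its image under $1-iJ$ lies in $\gamma$. Therefore
$$
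|Q(v,w)-Q(w,v)|\leq2\Lambda|v||w|.
$$
It follows that
$$
Q(Jv,w)-iQ(v,w)=\big(Q(Jv,w)-Q(w,Jv)\big)+i\big(Q(w,v)-Q(v,w)\big)
$$
has norm at most $C|v||w|$. As $|\kappa w|\geq|w|$, we get $|\db\gamma(v)|\leq C|v|$.
\hfill$\Box$

\subsection{Residues along the diagonal}\label{sub:res}
\mbox{}

{\bf Proof of Lemma \ref{lem:res}.}
By \eqref{eq:ds}, $d\sigma$ induces a complex linear isomorphism from the normal bundle of $\Delta$ in $Y\times Y$ onto $E=\gamma^*\cS\subset Y\times\C^m$. Hence $\sigma/|\sigma|$ extends smoothly to the oriented real blow-up of $Y\times Y$ along $\Delta$. This is a compact manifold with boundary, so $\theta^l\wedge\Psi$ is integrable. Its boundary is identified with the unit sphere bundle $S(E)$, and there $\sigma/|\sigma|$ is the natural map $S(E)\to S^{2m-1}$.

Let $\lambda$ be the pull-back of the standard contact form of $S^{2m-1}$, normalized to have integral $1$ on the Hopf circles. Then $\theta=d\lambda$. Orient $S(E)$ as the boundary of the disc bundle. Stokes' theorem and integration along the Hopf circles give
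$$
\int\theta^l\wedge\Psi=-\int_{S(E)}\lambda\wedge\theta^{l-1}\wedge\Psi|_\Delta=-\int_{\PP(E)}\xi^{l-1}\wedge\Psi|_\Delta.
$$
Here $\PP(E)$ is the bundle of lines in $E$, and $\xi$, the pull-back of $\omega_{FS}$, represents $c_1(\cO_{\PP(E)}(1))$. The fibre integral of $[\xi]^{l-1}$ is $0$ for $l<p$ and $1$ for $l=p$. For $l=p+1$ it is $-c_1(E)=[c]$, by the relation $[\xi]^p+c_1(E)[\xi]^{p-1}+\cdots+c_p(E)=0$.
\hfill$\Box$

\section{Components of an intersection}\label{sec:bezout}

We now prove Theorem \ref{thm:bezout}. From here on the constants may depend on $J$ and $r$, but never on the submanifolds $Y_i$ or on the parameter $\delta$. Put
$$
X=M^r,\qquad Z=Y_1\times\cdots\times Y_r,\qquad q=p_1+\cdots+p_r,\qquad N=m(r-1)+1,
$$
and define
$$
s:X\to\C^N,\qquad s(x_1,\ldots,x_r)=\big(\sigma(x_1,x_2),\ldots,\sigma(x_1,x_r),0\big).
$$
The last coordinate will be useful in Section \ref{sec:sing}. The intersection of the $Y_i$ is homeomorphic to $W=Z\cap s^{-1}(0)$. We shall see that each component of $W$ takes up a definite part of the volume of the graph of $s/\delta$ when $\delta$ is small.

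\subsection{A lower bound for the volume}

The following is the usual density estimate for almost calibrated submanifolds.

\begin{lemma}\label{lem:density}
Let $\Psi$ be a closed $k$-form, $k\geq2$, on a closed Riemannian manifold, and let $\rho>0$. There is $v_0>0$ with the following property. If $\Gamma$ is a closed oriented $k$-dimensional submanifold whose volume form is at most $\Psi|_\Gamma$, and $z\in\Gamma$, then the component of $\Gamma\cap B(z,\rho)$ through $z$ has volume at least $v_0$.
\end{lemma}

{\bf Proof.}
Decrease $\rho$ so that normal coordinates are $2$-bilipschitz on balls of radius $\rho$. For $t<\rho$ let $\Gamma_t$ be the part of the component within distance $t$ of $z$, and let $V(t)>0$ be its volume. For almost every $t$ the set $\Gamma_t$ is a compact manifold with boundary, and $\vol(\partial\Gamma_t)\leq V'(t)$ by the coarea formula. By the euclidean isoperimetric inequality \cite[4.2.10]{Fe69}, $\partial\Gamma_t$ bounds an integral current $T$ in the ball, of mass at most $CV'(t)^{k/(k-1)}$. Since $\Psi$ is exact on the ball,
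$$
V(t)\leq\int_{\Gamma_t}\Psi=T(\Psi)\leq CV'(t)^{k/(k-1)}.
$$
So the increasing function $V^{1/k}$ has derivative at least a fixed positive constant almost everywhere. The result follows by integration.
\hfill$\Box$

\subsection{The B\'ezout inequality}
\mbox{}

{\bf Proof of Theorem \ref{thm:bezout}.}
By \eqref{eq:dbs} we have $|\db s|\leq C|s|$. Hence the maps $[s:\delta]:Z\to\CP^N$, $\delta>0$, are $B$-quasiholomorphic with $B$ independent of $\delta$. Let $\Gamma\subset X\times\CP^N$ be the graph of one of them. By Proposition \ref{prop:pos}, for a fixed large $A$, its volume form is at most the restriction of
$$
\Psi=2\cdot5^q(A\omega+\omega_{FS})^q.
$$
The map takes values in an affine chart, so it is null-homotopic, and
$$
\vol\Gamma\leq C\int_Z\omega^q\leq C\deg Y_1\cdots\deg Y_r.
$$

Take points $z_1,\ldots,z_l$ in different components of $W$. A decreasing intersection of compact connected sets is connected, so for small $\delta$ these points lie in different components of $Z\cap\{|s|\leq\delta\}$. Let $\rho$ be the radius of the ball $\{[w:1]:|w|<1\}\subset\CP^N$ and put $\hat z_i=(z_i,[0:1])$. The component of $\Gamma\cap B(\hat z_i,\rho)$ through $\hat z_i$ projects onto a connected subset of $Z\cap\{|s|<\delta\}$ containing $z_i$. These $l$ components are therefore disjoint, and Lemma \ref{lem:density} gives $lv_0\leq\vol\Gamma$.
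\hfill$\Box$

\section{Betti numbers of singular intersections}\label{sec:sing}

We keep the notation of Section \ref{sec:bezout}. In view of \eqref{eq:e}, Theorem \ref{thm:sing} is a consequence of the following statement.

\begin{theorem}\label{thm:sing2}
There is a constant $C=C(M,\omega,J,r)$ such that
$$
b(Y_1\cap\cdots\cap Y_r)\leq C\,e(Y_1)\cdots e(Y_r).
$$
\end{theorem}

\subsection{Reduction to a volume estimate}

As in \cite{Mi64}, we apply Morse theory to shrinking neighbourhoods of $W$. We first replace the equations $s=0$ by a single function, using Lagrange multipliers (the Cayley trick). Regard $s$ as a column vector, let $S$ be the unit sphere of row vectors $t\in\C^N$, and put
$$
F:Z\times S\to\R,\qquad F(x,t)=\re\big(t\,s(x)\big).
$$

Extend the matrix function $J$ smoothly to $\R^m$. Then $J_y-J_x$ is a linear function of $y-x$ with smooth coefficients. Since $y-x=\re\sigma$, formula \eqref{eq:ds} shows that
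\begin{equation}\label{eq:mu}
\db s=\mu\,(s+\bar s)
\end{equation}
for a fixed $N\times N$ matrix $\mu$ of smooth $(0,1)$-forms on $X$. Thus
\begin{equation}\label{eq:dF}
dF(v,\dot t)=\re\big(\dot t\,s+t\,\partial s(v)+t\,\mu(v)(s+\bar s)\big).
\end{equation}

We collect the quantities in \eqref{eq:dF} into a map to a fixed projective manifold. Let $\gamma$ be the Gauss map of $Z\subset X\subset\R^{mr}$, and let
$$
Z'=Z\times\CP^{N-1},\qquad K_0=\CP^{N-1}\times\Gr(q,mr),\qquad\varphi(x,[t])=([t],\gamma(x)).
$$
On $K_0$ consider the hermitian holomorphic bundle
$$
\cV=\cO^N\oplus\big(\cO(1)\otimes\cS^*\big).
$$
Let $\eta$ be the restriction of $t\,\partial s$ to $\gamma=T^{1,0}Z$. It is linear in $t$, so $G=(s,\eta)$ is a section of $\varphi^*\cV$. Fix a K\"ahler form on $K=\PP(\cV\oplus\cO)$, which contains the total space of $\cV$. For $\delta>0$ define
$$
f_\delta=[G:\delta]=G/\delta:Z'\to K.
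$$
The estimate below is proved in Subsection \ref{sub:twist}.

\begin{proposition}\label{prop:key}
The graph of $f_\delta$ has volume at most $C\,e(Z)$, for every $\delta>0$.
\end{proposition}

{\bf Proof of Theorem \ref{thm:sing2}.}
Expanding the powers of $c_1(Z)$ and $[\omega]$ gives $e(Z)\leq C\prod e(Y_i)$. So we have to show that $b(W)\leq C\,e(Z)$.

Choose $\rho$ so that $X\times S\subset\R^{mr}\times\C^N$ lies in the ball of radius $\rho$ about the origin. There is a constant $R$ such that
\begin{equation}\label{eq:region}
|F|\leq4\rho\delta\ \text{ and }\ |\nabla F|\leq\delta\quad\Longrightarrow\quad|G|<R\delta.
\end{equation}
Indeed, the gradient of $t\mapsto\re(ts)$ in $\C^N$ has norm $|s|$ and radial component $F$, so $|s|\leq(1+4\rho)\delta$. Then \eqref{eq:dF}, applied to $(v,0)$ and $(Jv,0)$, bounds the real and imaginary parts of $t\,\partial s(v)$ by $C\delta|v|$.

Let $U=\{|G|<R\delta\}\subset Z\times S$, and let $H$ be the metric induced on $Z\times S$ by
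$$
\iota:Z\times S\to X\times S\times K,\qquad\iota(x,t)=\big(x,t,f_\delta(x,[t])\big).
$$
Integrating along the Hopf circles and using Proposition \ref{prop:key}, we get $\vol_H(Z\times S)\leq C\,e(Z)$.

We check the hypotheses of Lemma \ref{lem:count} for $F/\delta$. Let $\cC$ be the set of triples $(x,t,\zeta)\in X\times S\times\cV$ such that $|\zeta|\leq R$ and $\zeta$ lies over a point $([t],E)$ with $E\subset T^{1,0}_xX$. This is a compact manifold with boundary, independent of $Z$ and $\delta$, and it contains $\iota(U)$. The tangent space of $Z\times S$ is $\re E\times T_tS$ with $E=\gamma(x)$. By \eqref{eq:dF}, the linear form $dF/\delta$ on this space is a fixed smooth expression in $x$, $t$ and $\zeta=G/\delta$. Hence on $U$ both $\Pi$ and $\nabla F/\delta$ are compositions of $\iota$ with fixed smooth maps on $\cC$. Their derivatives are therefore bounded by $L|v|_H$, with $L$ independent of $Z$ and $\delta$.

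Lemma \ref{lem:count} gives a Morse function $\psi=F/\delta+\langle u,\cdot\rangle$, $|u|\leq1$, with at most $C\,e(Z)$ critical points in $U$. Note that $|\psi-F/\delta|\leq\rho$. Choose regular values $a_-\in(-3\rho,-2\rho)$ and $a_+\in(2\rho,3\rho)$, and let $\Sigma_\pm=\{\psi\leq a_\pm\}$. By \eqref{eq:region}, every critical point with value between $a_-$ and $a_+$ lies in $U$. So
$$
\dim H_*(\Sigma_+,\Sigma_-)\leq C\,e(Z).
$$

On $\Sigma_-$ we have $F<0$, hence $s\neq0$. Thus the projection to $Z$ maps the pair $(\Sigma_+,\Sigma_-)$ to $(Z,Z\setminus W)$. Since the last coordinate of $s$ vanishes, this projection has the section
$$
t(x)=\frac{(0,\ldots,0,1)-\bar s(x)^T}{\sqrt{1+|s(x)|^2}},\qquad\text{with}\qquad F(x,t(x))=-\frac{|s(x)|^2}{\sqrt{1+|s(x)|^2}}.
$$
The section maps $Z$ into $\Sigma_+$, and it maps $Z_\delta=\{x\in Z:F(x,t(x))\leq-4\rho\delta\}$ into $\Sigma_-$. Consequently the natural map
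$$
H_*(Z,Z_\delta)\to H_*(Z,Z\setminus W)
$$
factors through $H_*(\Sigma_+,\Sigma_-)$ and has rank at most $C\,e(Z)$. Every compact subset of $Z\setminus W$ is contained in $Z_\delta$ for small $\delta$, so $\dim H_*(Z,Z\setminus W)\leq C\,e(Z)$. Finally $Z$ is closed and oriented, and Alexander--Lefschetz duality \cite[6.2.17]{Sp66} gives $\check H^j(W)\cong H_{2q-j}(Z,Z\setminus W)$.
\hfill$\Box$

\subsection{A twisted almost complex structure}\label{sub:twist}

To make the maps $f_\delta$ uniformly quasiholomorphic we have to modify the product structure of $Z'$. Give $X\times(\C^N\setminus\{0\})$ the almost complex structure whose $(1,0)$-forms are spanned by those of $X$ and by the entries of
$$
\vartheta=dt+t\mu.
$$
This structure is standard on the fibres over $X$ and is invariant under $\C^*$. It descends to a structure $J'$ on $X'=X\times\CP^{N-1}$ of the form $J'(v,w)=(Jv,iw+Tv)$, for a fixed tensor $T$. For a fixed large $A'$, the form $\omega'=A'\omega+\omega_{FS}$ tames $J'$. The manifold $(X',\omega',J')$ does not depend on $Z$, and $Z'$ is a pseudoholomorphic submanifold of it.

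The projection $Z'\to Z$ is pseudoholomorphic. So by Lemma \ref{lem:qh} the map $\varphi$ is quasiholomorphic, with a constant independent of $Z$. We write $\nabla$ for the pull-back of the Chern connection of $\cV$, and likewise for $\cS$ and $\cS^*$.

\begin{lemma}\label{lem:G}
On $(Z',J')$ we have $|\nabla^{0,1}G|\leq C|G|$.
\end{lemma}

{\bf Proof.}
For the component $s$ this is \eqref{eq:mu}. For $\eta$ we work on $Z\times(\C^N\setminus\{0\})$, at a point with $|t|=1$. A $(0,1)$-vector of $Z'$ has there a $(0,1)$-lift $V$ of comparable norm, and the connection form of $\cO(1)$ is bounded. So we may regard $\eta$ as a section of $\gamma^*\cS^*$, and it suffices to prove that
\begin{equation}\label{eq:goal}
|(\nabla_V\eta)(U)|\leq C(|s|+|\eta|)\,|V||U|,\qquad U\in T^{1,0}Z.
\end{equation}

Consider the $(1,0)$-form $\tilde\eta=t\,\partial s=t\,ds-t\mu(s+\bar s)$ on $X\times(\C^N\setminus\{0\})$. Its differential is
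$$
d\tilde\eta=\vartheta\wedge ds+t\mu\wedge d\bar s-d(t\mu)\,(s+\bar s).
$$
The $(1,1)$-parts of the first two terms are $\vartheta\wedge\db s$ and $t\mu\wedge\overline{\db s}$. Hence $|(d\tilde\eta)^{1,1}|\leq C|s|$ where $|t|=1$.

Let $V_0\in T^{0,1}Z$ be the projection of $V$. Extend $U$ and $\bar V_0$ to local sections of $T^{1,0}Z=\gamma^*\cS$ whose covariant derivatives vanish at the given point. The connection on $\cS$ is the orthogonal projection of the ordinary derivative. So at that point $d_vU=d\gamma(v)U\in\gamma^\perp$ for every real vector $v$. Writing $V_0=v+iJv$ we find $d_{V_0}U=2\,\db\gamma(v)U$. By Lemma \ref{lem:qh} this has norm at most $C|V||U|$. The same holds for $d_UV_0$, which is the conjugate of $d_{\bar U}\bar V_0$. Therefore
$$
|[V_0,U]|\leq C|V||U|.
$$

Extend $V$ to a $(0,1)$-field which projects to $V_0$, and lift $U$ to a $(1,0)$-field $\tilde U$ of comparable norm. The form $\tilde\eta$ vanishes on $V$ and on the vectors tangent to the fibres over $Z$. So at our point
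$$
d\tilde\eta(V,\tilde U)=V\big(\tilde\eta(\tilde U)\big)-\tilde\eta([V,\tilde U])=(\nabla_V\eta)(U)-\eta\big([V_0,U]^{1,0}\big).
$$
The left hand side involves only $(d\tilde\eta)^{1,1}$, and \eqref{eq:goal} follows.
\hfill$\Box$

{\bf Proof of Proposition \ref{prop:key}.}
The Chern connection splits $TK$ into complex horizontal and vertical subbundles. The horizontal part of $\db f_\delta$ is the lift of $\db\varphi$, which is bounded. The vertical part has norm at most
$$
C\,\frac{|\nabla^{0,1}G|}{\sqrt{|G|^2+\delta^2}},
$$
which is bounded by Lemma \ref{lem:G}. So $f_\delta$ is $B$-quasiholomorphic with $B$ independent of $Z$ and $\delta$. We apply Proposition \ref{prop:pos} in $X'$. For a fixed large $A$, the volume of the graph is at most
$$
C\int_{Z'}(A\omega'+f_\delta^*\omega_K)^{q+N-1}.
$$
The map $f_\delta$ is homotopic to the composition of $\varphi$ with the zero section of $\cV$. Hence $f_\delta^*[\omega_K]$ is a fixed linear combination of $[\omega_{FS}]$ and $c_1(Z)$. The integral is then a fixed linear combination of the numbers $\int_Zc_1(Z)^j[\omega]^{q-j}$, and so it is at most $C\,e(Z)$.
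\hfill$\Box$

\section{Applications and examples}\label{sec:appl}

\subsection{Fixed point sets}
\mbox{}

{\bf Proof of Corollary \ref{cor:dyn}.}
Let $\dim M=2n$. The graph $\Gamma_f$ is a pseudoholomorphic submanifold of $M\times M$, isomorphic to $(M,J)$. Therefore
$$
e(\Gamma_f)=\sum_{j=0}^n\Big|\int_Mc_1(M)^j\big([\omega]+f^*[\omega]\big)^{n-j}\Big|\leq C\|f^*\|,
$$
because $(f^*[\omega])^l=f^*([\omega]^l)$ for all $l\geq0$. The sets $\Fix f$ and $Y\cap f^{-1}(Y')$ are homeomorphic to the intersections of $\Gamma_f$ with $\Delta$ and with $Y\times Y'$, respectively. Now apply Theorem \ref{thm:sing2} in $M\times M$. For the iterates use $\|(f^k)^*\|\leq\|f^*\|^k$.
\hfill$\Box$

\subsection{Chern numbers}

The estimate \eqref{eq:e} involves only the first Chern class. Theorem \ref{thm:degrees} controls the other classes as well.

\begin{proposition}\label{prop:chern}
Let $Y$ be a pseudoholomorphic submanifold of complex dimension $p$, and let $j=i_1+\cdots+i_l\leq p$. Then
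$$
\Big|\int_Yc_{i_1}(Y)\cdots c_{i_l}(Y)\,[\omega]^{p-j}\Big|\leq C(\deg Y)^{j+1}.
$$
In particular, the Chern numbers take finitely many values on the pseudoholomorphic submanifolds of bounded degree.
\end{proposition}

{\bf Proof.}
The product of Chern classes is represented by the pull-back under $\gamma$ of a fixed $2j$-form on $\Gr(p,m)$. This pull-back has bounded $h_\gamma$-norm. In an $h_\gamma$-orthonormal coframe it is a sum of boundedly many products of $j$ two-forms of bounded $h_\gamma$-norm. The form $\omega$ has bounded norm for the metric attached to a constant map. By Lemma \ref{lem:mixed} and Proposition \ref{prop:pos}, the integrand is at most $C\beta^j\wedge\alpha^{p-j}$ in absolute value. Its integral is at most $Cd_j$, and Theorem \ref{thm:degrees} applies.
\hfill$\Box$

\subsubsection{Example 1.}
A smooth hypersurface $Y\subset\CP^{p+1}$ of degree $d$ has
$$
\chi(Y)=\frac{(1-d)^{p+2}-1}{d}+p+2,\qquad\int_Yc_1(Y)^j[\omega_{FS}]^{p-j}=(p+2-d)^jd.
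$$
So the exponents in Theorem \ref{thm:MT} and Proposition \ref{prop:chern} are optimal. Transverse intersections of $r$ hypersurfaces in $\CP^r$ show the same for Theorem \ref{thm:bezout}. The map $[z_0:\cdots:z_n]\mapsto[z_0^d:\cdots:z_n^d]$, $d\geq2$, has $1+d+\cdots+d^n$ fixed points, and $\|f^*\|$ is of order $d^n$. So the linear bound of Corollary \ref{cor:dyn} is optimal too. We make no such claim for the exponents of Theorem \ref{thm:sing}.

\subsubsection{Example 2.}
Let $J$ be non-integrable and let $\mu$ be any $N\times N$ matrix of $(0,1)$-forms on $M$. The construction of Subsection \ref{sub:twist} gives a tame non-integrable structure on $M\times\CP^{N-1}$. Over an embedded pseudoholomorphic curve of $M$, the matrix $\mu$ defines a holomorphic vector bundle. The preimage of the curve is its projectivization, which is a projective manifold of dimension $N$. Thus $M\times\CP^{N-1}$ contains pseudoholomorphic submanifolds of every complex dimension $1\leq p<N$ and of unbounded degree, as soon as $M$ contains a curve. Algebraic geometry bounds their topology with a constant which depends on the curve. Theorem \ref{thm:MT} gives one constant for all of them.

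\end{document}
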